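\documentclass[reqno,11pt,oneside]{amsart}

\usepackage{amsmath,amsthm,amssymb,hyperref}
\usepackage[scale=0.73]{geometry}

\def\IC{{\mathbb C}} \def\IP{{\mathbb P}} \def\IR{{\mathbb R}} \def\IZ{{\mathbb Z}}
\def\cb{{\mathcal B}} \def\cc{{\mathcal C}}
\def\bO{{\mathbf O}}
\def\ddb{\partial\bar\partial}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\begin{document}

\title[Calabi-Yau threefolds which collapse with bounded curvature]{On a class of Calabi-Yau threefolds which collapse with bounded curvature}
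\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We construct Ricci-flat K\"ahler metrics of holonomy $SU(3)$, on a fixed closed simply connected six-manifold, whose sectional curvature is bounded by one and whose injectivity radius tends to zero uniformly at all points. Such a collapse was known to be impossible for Calabi-Yau manifolds in lower dimension, and in any dimension under a diameter bound. Our threefolds are the Jacobian fibrations of an explicit degenerating pencil of curves of genus two. They show that the question of Cheeger, Fukaya and Gromov on invariant metrics has a negative answer in the Ricci-flat category, even for closed manifolds which are collapsed everywhere.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Our purpose in this paper is to decide whether a closed simply connected Ricci-flat manifold can collapse with bounded curvature. That is, we ask for a closed simply connected manifold $X$ and a sequence of Ricci-flat metrics $g_i$ on $X$ such that
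\begin{equation}\label{e:collapse}
|\sec_{g_i}|\le 1,\qquad \sup_{q\in X}\ \inj_{g_i}(q)\longrightarrow 0 .
\end{equation}
We show in theorem \ref{t:main} that such sequences exist, with every $(X,g_i)$ a projective Calabi-Yau threefold of holonomy $SU(3)$.

The problem comes from the structure theory of collapsed manifolds, which we recall in section 1.1 together with the earlier results. The threefolds are introduced in section 1.2. Sections 1.3 and 1.4 describe the plan of the paper and of the proof.

\subsection{Riemannian motivation}

The obvious Ricci-flat solutions of \eqref{e:collapse} are obtained by shrinking a flat factor, and they have infinite fundamental group. There is a good reason to suspect that no others exist. Building on the work of Cheeger and Gromov \cite{CG} and of Fukaya, Cheeger, Fukaya and Gromov \cite{CFG} proved that a sufficiently collapsed metric of bounded curvature is $C^1$-close to a metric with continuous local symmetries. These symmetries form a \emph{nilpotent Killing structure} of positive rank. They asked whether the symmetric metric can be chosen K\"ahler, or Einstein, when the original one is; see also \cite[question 1.2]{HRW}. A closed simply connected Ricci-flat manifold has no local Killing fields at all. So if the Ricci-flat condition could always be preserved, \eqref{e:collapse} would be impossible on such a manifold.

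This is what happens in the two cases which were understood. In dimension at most three a Ricci-flat metric is flat. In dimension four \eqref{e:collapse} forces the Euler characteristic to vanish \cite{CG}, and then the metric is flat by the Chern-Gauss-Bonnet formula; Cheeger and Tian \cite{CT} proved a far-reaching local form of this fact. In higher dimension, Huang, Rong and Wang \cite{HRW} proved that a Calabi-Yau manifold which is sufficiently collapsed with bounded curvature \emph{and bounded diameter} carries a Ricci-flat K\"ahler metric compatible with a pure nilpotent Killing structure. In particular it is not simply connected. Almost Ricci-flat manifolds of bounded curvature and diameter had been studied by Naber and Tian \cite{NT}. What remains is the case of unbounded diameter, in which the collapsing directions may change from one part of the manifold to another.

Many collapsing families of Calabi-Yau metrics have been built by gluing, beginning with the elliptic K3 surfaces of Gross and Wilson \cite{GW}; see for instance \cite{Foscolo,HSVZ,CVZ,Li}. For abelian fibrations in any dimension, the collapse has bounded curvature away from the singular fibers \cite{GTZ}. But each of these gluing constructions contains bubbles, such as the Taub-NUT space, which are not collapsed at the scale of their curvature. They therefore do not satisfy \eqref{e:collapse} after any rescaling. We know of no earlier simply connected Ricci-flat example. With a positive Einstein constant there are the torus bundles of Wang and Ziller \cite{WZ}, which collapse along global Killing fields.

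\subsection{Geometric setup}

Consider the curves of genus two
\begin{equation}\label{e:curve}
\upsilon^2=z^4+z\,\xi+\xi^2+\xi^4+w\,\xi^5+w^4\xi^6,\qquad zw=t .
\end{equation}
For small $t\neq0$ they form a pencil over the $z$-line $B_t\cong\IP^1$, with twenty nodal members. Let $\pi:X_t\to B_t$ be the family of their Jacobians, completed in the usual way at the twenty points. Then $X_t$ is a simply connected Calabi-Yau threefold. Calabi-Yau threefolds of this kind were studied by Saito \cite{Saito} in connection with mirror symmetry.

We put $t=e^{-L}$ and let $L\to\infty$. The base then breaks into two spheres joined by a long neck, and ten singular fibers lie over each sphere. Over the first sphere, one cycle of the fiber becomes very short. This cycle does not vanish at any of the ten singular fibers on that side. Over the second sphere the same is true of a different cycle. Along the neck, the second cycle becomes short before the first one ceases to be short. Each of the two cycles is null-homotopic in $X_t$, but only because of singular fibers which are far away from the region where it is needed.

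Our metrics do have Taub-NUT bubbles, of curvature about $\log L$. However, through every point, including the points of the bubbles, there passes a locally essential loop of length at most a constant times $L^{-1/2}$. After rescaling we obtain
\[
|\sec|\le1,\qquad \sup_q\ \inj(q)\le C\sqrt{\frac{\log L}{L}} .
\]

\subsection{Outline}

Section \ref{s:prelim} collects the known results that we use. In section \ref{s:three} we construct the threefolds $X_t$ and describe their periods uniformly in $t$. We write down an approximately Ricci-flat K\"ahler metric in section \ref{s:metric}, and estimate its curvature, its error and its local volumes in section \ref{s:est}. Section \ref{s:correct} contains a general criterion for correcting such a metric. The main theorem and its consequences are in section \ref{s:main}, and some remaining questions are listed in section \ref{s:outlook}.

\subsection{A short guide to the proof}

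The approximate metric is built on the pattern of Gross and Wilson \cite{GW}. Away from the singular fibers it is the semi-flat metric of Greene, Shapere, Vafa and Yau \cite{GSVY}, with fibers of volume one and a very large base. (For semi-flat metrics on abelian fibered threefolds see also \cite{LZ}.) Near a singular fiber we add the correction of Ooguri and Vafa \cite{OV}. We do this within the Gibbons-Hawking ansatz for a two-torus action \cite{PP,Zharkov}, which takes care of the off-diagonal periods at no cost. None of these local models is new. The point is to use them on a family whose complex structure degenerates at the same time, and so fast that the collapse outruns the curvature.

Write $\ell=\log L$ and multiply the approximate metric by $\ell$. We prove four facts about the result.
\begin{itemize}
\item The curvature and all its derivatives are bounded (proposition \ref{p:curv}).
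\item The error $F$ in the Monge-Amp\`ere equation has $\int F^2\le C\ell^4L^{-2}$ (lemma \ref{l:error}).
\item Every unit ball has volume at least $cL^{-1}$ (lemma \ref{l:vol}).
\item Every point lies on a locally essential loop of length at most $C(\ell/L)^{1/2}$ (lemma \ref{l:loops}).
\end{itemize}

Thus the total error is small compared with the volume of any single unit ball. This is enough to control the Ricci-flat metric given by Yau's theorem. Indeed, on a compact K\"ahler manifold the $L^2$ norm of $i\ddb\varphi$ equals that of its trace. Combined with interior estimates, this makes $i\ddb\varphi$ uniformly small (proposition \ref{p:correct}). We never estimate $\varphi$ itself, so the large diameter plays no role.

\section{Preliminaries}\label{s:prelim}

The letters $C,c,C_k$ denote positive constants independent of $L$, which may change from line to line, and $L$ is always taken sufficiently large. We write $f\asymp g$ if $cg\le f\le Cg$.

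\subsection{Periods of nodal curves}

The following description of the period matrix is classical. It is proved on the versal deformation and then pulled back.

\begin{proposition}[\cite{Fay}, chapter III; \cite{Namikawa}]\label{p:periods}
Consider a generically smooth holomorphic family of stable curves of genus two over a complex manifold. Suppose that the fiber over $o$ is irreducible. Suppose that it has either two nodes, at which the family has local equations $uu'=q_1$ and $uu'=q_2$, or one node with equation $uu'=q_2$, in which case we put $q_1=1$. Near $o$ there is a symplectic basis $\mathsf a_1,\mathsf a_2,\mathsf b_1,\mathsf b_2$ of the homology of the smooth fibers with the following properties.
\begin{enumerate}
\item The $\mathsf a_j$ are single valued, and $\mathsf a_j$ is the vanishing cycle of the node $uu'=q_j$.
\item The differentials dual to $\mathsf a_1,\mathsf a_2$ extend to a holomorphic frame of the Hodge bundle.
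\item The period matrix is $Z=\frac1{2\pi i}\diag(\log q_1,\log q_2)+Z^\flat$, with $Z^\flat$ holomorphic at $o$. If there is only one node, then $\im Z^\flat_{11}(o)>0$.
\end{enumerate}
\end{proposition}

We always write $Y=\im Z$, and $Y^{jk}$ for the entries of $Y^{-1}$.

\subsection{The Ooguri-Vafa potential}\label{s:ov}

For $x_1\in\IR$ and $p\in\IC^*$ put
\[
E(x_1,p)=-\frac1\pi\sum_{n\ge1}(-1)^nK_0(2\pi n|p|)\,\frac{\cos 2\pi nx_1}{(2\pi n)^2},\qquad
U=\partial_{x_1}^2E,\qquad \Gamma=U-\frac1{2\pi}\log|p| ,
\]
where $K_0$ is the modified Bessel function. These are fixed functions, even and of period one in $x_1$. Bessel's equation gives $\Delta_pE=-U$, where $\Delta_p=4\partial_p\partial_{\bar p}$. For $|p|\ge1$, the derivatives of $E$ of each order $k\ge0$ are bounded by $C_ke^{-|p|}$. Poisson summation gives the behavior near $p=0$.

\begin{proposition}[\cite{OV}; \cite{GW}, section 3]\label{p:ov}
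The function $\Gamma$ extends to a harmonic function on the complement in $\IR\times\IC$ of the points $(n+\frac12,0)$, $n\in\IZ$. Near each of these points it differs by a smooth function from $1/(4\pi r)$, where $r$ is the distance to the point.
\end{proposition}

We call these points the \emph{poles}.

\subsection{The Monge-Amp\`ere equation}

\begin{theorem}[\cite{Yau}]\label{t:yau}
Let $(X,\omega)$ be a compact connected K\"ahler $n$-fold and $f$ a smooth positive function of mean one. There is a unique K\"ahler form $\omega'=\omega+i\ddb\varphi$ with $\omega'^n=f\omega^n$. It depends continuously on $f$ in the $C^\infty$ topology.
\end{theorem}

The next result is what allows us to work without a lower bound on the injectivity radius.

\begin{proposition}[\cite{TY}, proposition 1.2; \cite{WY}, theorem 9 and its proof]\label{p:charts}
Let $(X,\omega)$ be a complete K\"ahler $n$-fold with $|\nabla^k\Rm|\le C_k$ for all $k\ge0$. Every point of $X$ is the image of the origin under a holomorphic immersion $\psi$ of a ball in $\IC^n$, such that $\psi^*\omega$ is uniformly equivalent to the Euclidean form and its coefficients have bounded derivatives of each order. The radius and the bounds depend only on $n$ and the $C_k$.
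\end{proposition}

\begin{proposition}[interior estimates]\label{p:ek}
Let $\omega'$ be a K\"ahler form on a ball in $\IC^n$, uniformly equivalent to the Euclidean form $\omega_0$. Suppose that $\omega'^n/\omega_0^n$ has bounded derivatives of each order. Then on the ball of half the radius, the derivatives of each order of the coefficients of $\omega'$ are bounded in terms of these data.
\end{proposition}

This is the Evans-Krylov estimate, in the form given in \cite{Wang}, followed by the Schauder estimates. No bound on a potential has to be assumed. The Poincar\'e lemma and the $L^2$ estimate for $\bar\partial$ produce a potential for $\omega'$ of bounded $L^2$ norm. Since its Laplacian is bounded, it is bounded on smaller balls.

\section{The threefolds $X_t$}\label{s:three}

\subsection{The pencil}

Let $\cb$ be the blow-up of $\IP^1_z\times\{|t|<t_0\}$ at the point $z=t=0$. It is covered by three charts, with coordinates $(z,w)$, $(z^{-1},t)$ and $(w^{-1},t)$, where $zw=t$. Its fiber $B_t$ is a projective line for $t\neq0$. The fiber $B_0$ is the union of the two lines $w=0$ and $z=0$.

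Over the first chart, \eqref{e:curve} defines a family of double covers of $\IP^1_\xi$. With $\xi=z\xi_1$ and $\upsilon=z^2\upsilon_1$ it becomes
\begin{equation}\label{e:curve1}
\upsilon_1^2=1+\xi_1^4+t\,\xi_1^5+z^{-2}\left(\xi_1+\xi_1^2+t^4\xi_1^6\right),
\end{equation}
which extends the family over the second chart. Equation \eqref{e:curve} is preserved by the symmetry
\begin{equation}\label{e:sym}
(\xi,\upsilon,z,w)\mapsto(\xi^{-1},\upsilon\xi^{-3},w,z),
\end{equation}
and we use this to extend over the third chart. Call the resulting family $\cc\to\cb$.

\begin{lemma}\label{l:types}
The fibers of $\cc$ over $B_0$ are irreducible stable curves. Up to units, the parameters $q_1,q_2$ of proposition \ref{p:periods} are those of table \ref{t:types}. At a point of type S, the functions $(\zeta,t)$ are local coordinates on $\cb$.
\end{lemma}

\begin{table}[!htb]
\begin{center}
\begin{tabular}{|c|l|cc|}
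\hline
Type & Points of $B_0$ & $q_1$ & $q_2$\\
\hline
N & the point $z=w=0$ & $z^2$ & $w^2$\\
S & ten points on each line & $\zeta$ & $t^2$\\
O & all other points & $1$ & $t^2$\\
\hline
\end{tabular}
\vspace{0.5em}
\caption{The local types of the family $\cc$ along $B_0$.}\label{t:types}
\end{center}
\end{table}

\begin{proof}
A double root of the binary sextic gives a node. Its parameter is a unit times the square of the difference of the two nearby roots.

\emph{Type N.} At $z=w=0$ the sextic $\xi^2(1+\xi^2)$ has double roots at $0,\infty$ and two simple roots. Put $\xi=z\xi_1$ in \eqref{e:curve} and divide by $z^2$. The result is holomorphic in $(z,w)$ and equals $\xi_1+\xi_1^2$ at $z=w=0$. So the two roots near $\xi=0$ differ by $z$ times a unit. The node at $\infty$ is handled by \eqref{e:sym}.

\emph{Types S and O.} By symmetry we may take $t=0$ and $z\in\IP^1\setminus\{0\}$ in \eqref{e:curve1}. There is a double root at $\xi_1=\infty$. Put $\xi_1^{-1}=t\xi_2$ and multiply the sextic by $t^4\xi_2^6$. We get $\xi_2^2+\xi_2+O(t^2)$, so this node has parameter $t^2$.

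The other four roots are those of $\xi_1^4+1$ if $z=\infty$, and otherwise those of $z^2\xi_1^4+\xi_1^2+\xi_1+z^2$. The discriminant of the last polynomial is $z^2P(z^2)$, where
\[
P(\lambda)=256\lambda^5-128\lambda^3+144\lambda^2-11\lambda-4 .
\]
Modulo $3$ we have $P'\equiv1-\lambda^4$, and the remainder of $P$ on division by $\lambda^4-1$ is $\lambda^3+2\lambda+2$. This remainder is prime to $\lambda\pm1$ and to $\lambda^2+1$. Hence $P$ has five distinct roots, all non-zero, and the discriminant has ten simple zeros in $\IC^*$. At a simple zero of the discriminant the quartic has one double root and two simple ones. The parameter $\zeta$ of the corresponding node then has a simple zero along $B_0$.

In every case the sextic has a simple root and no triple root, so the curve is irreducible and nodal.
\end{proof}

Since $B_0$ is compact, for small $t\ne0$ the pencil $\cc_t\to B_t$ has exactly twenty singular fibers, at the points $\zeta=0$. Each has one node, and the surface $\cc_t$ is smooth.

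\subsection{The Jacobian fibration}\label{s:jac}

Over the locus of smooth curves we take the family of Jacobians. Locally it is the quotient of $\IC^2$, with coordinates $v=(v_1,v_2)$, by the lattice $\IZ^2+Z\IZ^2$.

Near a point of type S, multiply $\zeta$ by a unit so that
\begin{equation}\label{e:ZS}
Z_{11}=\frac{\log\zeta}{2\pi i},\qquad Z_{12}\ \text{ and }\ Z_{22}-\frac{\log t}{\pi i}\ \text{ are holomorphic in }(\zeta,t).
\end{equation}
Fix $0<\delta<\frac14$ such that the twenty discs $|\zeta|\le 2\delta$ are disjoint and \eqref{e:ZS} holds in a neighborhood of each of them. For $t\ne0$ we fill in the fiber $\zeta=0$ by the standard rank one degeneration \cite{Mumford,Nakamura}, which we recall.

Let $N$ be the toric surface glued from copies $N_n$ of $\IC^2$, $n\in\IZ$, with coordinates
\[
u_n=e^{2\pi iv_1}\zeta^{-n},\qquad u_n'=e^{-2\pi iv_1}\zeta^{n+1},\qquad u_nu_n'=\zeta .
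\]
We restrict it to $|\zeta|<2\delta$. The translations by the two columns of $Z$ extend to automorphisms of $N\times\IC^*$, where $e^{2\pi iv_2}$ is the coordinate on $\IC^*$. The first of them sends $N_n\times\IC^*$ to $N_{n+1}\times\IC^*$. For small $t\neq0$ they generate a free and properly discontinuous action of $\IZ^2$, and the quotient is proper over the disc.

Gluing in these twenty quotients, we obtain a compact complex threefold $\pi:X_t\to B_t$. The construction is holomorphic in $t$, and $t$ is one of the coordinates in each chart of the total space. So the $X_t$, for small $t\ne0$, are the fibers of a proper submersion. They are all diffeomorphic to one closed manifold $X$.

\subsection{The volume form and the fundamental group}

In each chart of $\cb$, the differentials $d\xi/\upsilon$ and $\xi\,d\xi/\upsilon$, written in the variables of that chart, form a frame of the Hodge bundle. We have
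\begin{equation}\label{e:Omega}
\frac{dz}{z}\otimes\left(\frac{d\xi}{\upsilon}\wedge\frac{\xi\,d\xi}{\upsilon}\right)
=-\,d(z^{-1})\otimes\left(\frac{d\xi_1}{\upsilon_1}\wedge\frac{\xi_1d\xi_1}{\upsilon_1}\right),
\end{equation}
and similarly in the third chart. Thus \eqref{e:Omega} is a nowhere vanishing section, over all of $\cb$, of the relative dualizing sheaf of $\cb$ tensored with the determinant of the Hodge bundle. It defines a holomorphic three-form $\Omega$ on the union of the smooth fibers of $X_t$. By proposition \ref{p:periods}, near each point of $B_0$ we have
\[
\Omega=\rho\wedge dv_1\wedge dv_2,
\]
where $\rho$ is a local generator of the relative dualizing sheaf of $\cb$.

\begin{proposition}\label{p:cy}
The form $\Omega$ extends to a nowhere vanishing holomorphic form on $X_t$, and $X_t$ is simply connected.
\end{proposition}

\begin{proof}
The first claim follows from $2\pi i\,dv_1\wedge d\zeta=du_n\wedge du_n'$.

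The fundamental group of the union of the smooth fibers surjects onto $\pi_1(X_t)$. It is generated by loops in the zero section and loops in one fiber, say the Jacobian of the curve $\Sigma$. The zero section extends over $B_t\cong\IP^1$, so $\pi_1(X_t)$ is a quotient of $H_1(\Sigma,\IZ)$. Each vanishing cycle is represented by a circle in a chart $N_0$, which is contractible. So the vanishing cycles are trivial in $\pi_1(X_t)$.

It remains to see that they generate $H_1(\Sigma,\IZ)$. The Lefschetz fibration $\cc_t\to B_t$ has the section $(\xi_1,\upsilon_1)=(0,1)$. Hence the quotient of $H_1(\Sigma,\IZ)$ by the vanishing cycles is $H_1(\cc_t,\IZ)$. But \eqref{e:curve1} is a smooth conic in $(\upsilon_1,z^{-1})$ over the field $\IC(\xi_1)$. So $\cc_t$ is a rational surface, and $H_1(\cc_t,\IZ)=0$.
\end{proof}

\subsection{Uniform bounds on the periods}

From now on $t=e^{-L}$ and $\ell=\log L$. We call the preimage in $X_t$ of one of the twenty discs $|\zeta|<2\delta$ a \emph{tube}. By \eqref{e:ZS}, on these discs the functions
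\begin{equation}\label{e:bddS}
Y_{12},\qquad Y_{22}-L/\pi,\qquad \log|\rho/d\zeta|
\end{equation}
are bounded, together with all their $\zeta$-derivatives, uniformly in $L$. We call a point of $B_t$ \emph{regular} if it lies outside the twenty smaller discs $|\zeta|<\delta$.

\begin{lemma}\label{l:regular}
Every regular point is the center of a coordinate disc $|\sigma|<c$ in $B_t$, disjoint from the discs $|\zeta|\le\delta/2$, on which for some symplectic basis
\[
c\le Y_{11}\le CL,\qquad Y_{22}\asymp L,\qquad |Y_{12}|\le C,\qquad |dZ/d\sigma|\le C,\qquad |\rho/d\sigma|\asymp1 .
\]
\end{lemma}

\begin{proof}
Fix a small neighborhood of the point of type N. There we take $\sigma$ to be $\log z$ minus a constant, so that $d/d\sigma=z\partial_z-w\partial_w$. By table \ref{t:types},
\[
Y=\frac1\pi\diag\left(\log\frac1{|z|},\log\frac1{|w|}\right)+\im Z^\flat(z,w).
\]
Both diagonal entries are at least $1$ if the neighborhood is small, and their sum is $L/\pi+O(1)$. Interchange the two indices if necessary, so that $Y_{22}\ge Y_{11}$ at the center of the disc. All the bounds follow.

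The remaining regular points lie near a compact set of points of type O. We cover this set by finitely many charts $(\sigma,t)$ as in proposition \ref{p:periods}. In each of them $Y_{11}\asymp1$, $Y_{22}=L/\pi+O(1)$, and $Z_{12}$, $dZ/d\sigma$ and $(\rho/d\sigma)^{\pm1}$ are bounded holomorphic functions of $(\sigma,t)$.
\end{proof}

In particular, on these discs $Y\ge c\cdot\mathrm{Id}$, $\det Y\ge cL$ and $Y^{22}\le C/L$.

\section{The approximate metric}\label{s:metric}

\subsection{The ansatz}

We use the Gibbons-Hawking ansatz for torus actions \cite{PP,Zharkov}, in its Legendre transform form. We include the computation in order to fix the constants.

Let $H(x,p)$ be a smooth real function of $x\in\IR^2$ and $p=p_1+ip_2\in\IC$. Suppose that the matrix $V=(\partial_{x_j}\partial_{x_k}H)$ and the function $W=-\Delta_pH$ are positive. Put $y=\partial_xH$, let $s\in(\IR/\IZ)^2$, and take $p$ and $v=s+iy$ as complex coordinates. Define
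\[
\eta_j=dv_j-2i\,(\partial_py_j)\,dp,\qquad \Theta_j=\re\eta_j=ds_j+2\im\big((\partial_py_j)\,dp\big).
\]
Here and below $\partial_p$ is taken at fixed $x$. Note that $\im\eta=V\,dx$.

\begin{lemma}\label{l:ansatz}
The form $\omega=\frac i2\big(\sum V^{jk}\eta_j\wedge\bar\eta_k+W\,dp\wedge d\bar p\big)$ is K\"ahler. Its metric is
\begin{equation}\label{e:gh}
g=\sum V_{jk}\,dx_jdx_k+\sum V^{jk}\,\Theta_j\Theta_k+W|dp|^2 ,
\end{equation}
and its Riemannian measure is $W\,dx\,ds\,dp_1dp_2$. Moreover
\begin{equation}\label{e:dtheta}
d\Theta_j=2\sum_k\im\big(\partial_pV_{jk}\;dx_k\wedge dp\big)-\partial_{x_j}W\;dp_1\wedge dp_2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\Phi=x\cdot y-H$. Then $\partial\Phi=\frac1{2i}x\cdot dv-(\partial_pH)\,dp$, and $\bar\partial x=-\frac1{2i}V^{-1}\bar\eta$. Therefore
\[
\bar\partial\partial\Phi=\frac1{2i}\sum\bar\partial x_j\wedge\eta_j+\frac W4\,d\bar p\wedge dp ,
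\]
which says that $\omega=2i\ddb\Phi$. The remaining formulae follow directly from $\eta=\Theta+iV\,dx$ and the definition of $\Theta$.
\end{proof}

Translations in $s$ are isometries of $g$. Put $\vol_\Omega=\frac i8\Omega\wedge\bar\Omega$. Since $dy=V\,dx$ at fixed $p$, in the coordinates above we have
\begin{equation}\label{e:volO}
\vol_\Omega=|\rho/dp|^2\det V\;dx\,ds\,dp_1dp_2 .
\end{equation}

\subsection{Away from the singular fibers}

Let $p$ be any local coordinate on the base. Take $H=\frac12x^TYx-\psi_0(p)$, where
\[
\Delta_p\psi_0=W_0:=L\,\det Y\,|\rho/dp|^2 .
\]
Then $V=Y$ and $W=W_0$, because $Y$ is harmonic. We get the semi-flat form
\begin{equation}\label{e:sf}
\omega_{\rm sf}=\frac i2\Big(\sum Y^{jk}\eta_j\wedge\bar\eta_k+L\det Y\;\rho\wedge\bar\rho\Big),\qquad \eta=dv-(dZ)\,x,\qquad x=Y^{-1}\im v .
\end{equation}
In the flat real coordinates defined by $v=s'+Zx$, the first term is $\sum ds_j'\wedge dx_j$, the constant form of the principal polarization. The second term is $L$ times the fiber integral of $\vol_\Omega$. So $\omega_{\rm sf}$ is well defined on the union of the smooth fibers. By \eqref{e:volO}, its Riemannian measure is $L\vol_\Omega$.

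\subsection{Near a singular fiber}\label{s:tube}

Fix a tube. We use the coordinate $p=\Lambda\zeta$, where $\Lambda>0$ is chosen so that the function
\[
\kappa=L\,Y_{22}\,|\rho/dp|^2
\]
equals $1$ at $p=0$. By \eqref{e:bddS} we have $\Lambda\asymp L$, $\kappa\asymp1$ and $|\kappa-1|\le C|p|/L$. For $k\ge1$, the $p$-derivatives of order $k$ of $\kappa$, $Y_{12}$ and $Y_{22}$ are $O(L^{-k})$. Put
\[
a=\frac{\log\Lambda}{2\pi}\asymp\ell,\qquad \nu=\frac{Y_{12}}{Y_{22}}=O(L^{-1}).
\]
Then $Y_{11}=a-\frac1{2\pi}\log|p|$ and $W_0=\kappa\,(Y_{11}-\nu Y_{12})$.

We need two fixed cut-off functions with values in $[0,1]$. The first, $\chi$, is a function of $\zeta$, equal to $1$ for $|\zeta|\le\delta/4$ and supported in $|\zeta|<\delta/2$. The second, $\chi_0$, is a function of $p$, equal to $1$ near $0$ and supported in $|p|<1$. Put $\mu=-\frac1{2\pi}\chi_0\log|p|$. For $p\ne0$ we apply the ansatz to
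\begin{equation}\label{e:H}
H=\tfrac12x^TYx+\chi\,E(x_1,p)-\psi(p),\qquad \Delta_p\psi=W_0-(\kappa-1)\mu .
\end{equation}
Only $\Delta_p\psi$ enters the formula for $\omega$, so the local choice of $\psi$ is irrelevant. The term involving $\mu$ is there to cancel a logarithmic singularity of $W$ along $p=0$.

The matrix $V$ agrees with $Y$ except that $V_{11}=Y_{11}+\chi U$. Put
\[
A=V_{11}-\nu Y_{12},\qquad\text{so that}\qquad \det V=A\,Y_{22}.
\]
Using $\Delta_pE=-U$ we find
\begin{equation}\label{e:e}
W=\kappa A-e,\qquad e:=(\kappa-1)(\chi U+\mu)+2\nabla_p\chi\cdot\nabla_pE+E\,\Delta_p\chi .
\end{equation}
The functions $A,W,e$ depend only on $(x_1,p)$, and have period one in $x_1$.

\begin{lemma}\label{l:AW}
On the tube $A\ge c$ and $W\asymp A$. More precisely:
\begin{enumerate}
\item For $|p|\le2$, the functions $A-\Gamma-a$ and $W-\Gamma-a$ are smooth functions of $p$ alone, bounded uniformly in $L$ together with all their derivatives. Also $e=(\kappa-1)(\Gamma+\mu_1)$ for a fixed smooth function $\mu_1(p)$.
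\item For $|p|\ge1$ we have $A\asymp Y_{11}\le C\ell$. The derivatives of positive order of $A$ and $W$ are bounded. The derivatives of $e$ of order $k\ge0$ are bounded by $C_kL^{-1}|p|\,e^{-|p|}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $|p|\le2$ we have $\chi=1$ and $U+\mu=\Gamma+\mu_1$, where $\mu_1=\frac1{2\pi}(1-\chi_0)\log|p|$. Thus
\[
A=\Gamma+a-\nu Y_{12},\qquad W=\Gamma+\kappa\,(a-\nu Y_{12})-(\kappa-1)\mu_1 .
\]
This gives (1). As $\Gamma$ is bounded below in this region and $a\to\infty$, it also gives $W\asymp A\ge c\ell$ there.

For $|p|\ge1$ we have $\mu=0$. The bounds on the derivatives follow from the decay of $E$, since the $p$-derivatives of $\chi$ are $O(L^{-1})$. Finally $|A-Y_{11}|\le Ce^{-|p|}+C/L$. This is much smaller than $Y_{11}$, because $Y_{11}\ge a/2$ for $|p|\le\Lambda^{1/2}$ and $Y_{11}\ge\frac1{2\pi}\log 2$ everywhere. So $A\asymp Y_{11}$, and $W\asymp A$ by \eqref{e:e}.
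\end{proof}

It follows that $V\ge c\cdot\mathrm{Id}$ and $W\ge c$. Hence for each $p\neq0$ the map $x\mapsto y$ is a diffeomorphism of $\IR^2$. The translation $v\mapsto v+Zn$, for $n\in\IZ^2$, sends $x$ to $x+n$ and preserves $V$, $W$ and $\eta$. So the ansatz defines a K\"ahler form on the tube minus its singular fiber. It equals $\omega_{\rm sf}$ for $|\zeta|\ge\delta/2$. Completing squares in \eqref{e:gh}, its metric is
\begin{equation}\label{e:gdiag}
g=A\,dx_1^2+W|dp|^2+A^{-1}(\Theta_1-\nu\Theta_2)^2+Y_{22}\,(dx_2+\nu\,dx_1)^2+Y_{22}^{-1}\,\Theta_2^2 .
\end{equation}

\subsection{Extension across the singular fiber}

\begin{lemma}\label{l:smooth}
The metric \eqref{e:gdiag} extends to a smooth K\"ahler metric on the whole tube.
\end{lemma}

\begin{proof}
Put $h=x_1-\frac12$ and $r=(h^2+|p|^2)^{1/2}$, and work in the region $|h|<1$, $|p|<2$. By proposition \ref{p:ov} and lemma \ref{l:AW},
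\[
A=\frac1{4\pi r}+A_*,\qquad W=\frac1{4\pi r}+W_*,
\]
with $A_*$ and $W_*$ smooth in $(h,p)$. Since $\partial_{x_1}E$ vanishes at $x_1=0$,
\begin{equation}\label{e:y1}
y_1=a\,x_1+Y_{12}\,x_2+\int_0^{x_1}\Gamma\,dx_1=-\frac1{4\pi}\log(r-h)+S,\qquad S=a\,x_1+Y_{12}\,x_2+J(h,p),
\end{equation}
where $J$ is a fixed smooth function. To see this, note that $-\log(r-h)$ is a primitive of $1/r$ with respect to $h$, and is smooth along $h=-\frac12$.

Introduce the complex functions $\alpha=\sqrt{r-h}\;e^{2\pi is_1}$ and $\alpha'=p/\alpha$. Then
\[
p=\alpha\alpha',\qquad 2h=|\alpha'|^2-|\alpha|^2,\qquad 2r=|\alpha|^2+|\alpha'|^2 ,
\]
and $dx_1ds_1dp_1dp_2$ is $r/\pi$ times the Lebesgue measure in $(\alpha,\alpha')$. The holomorphic coordinates of section \ref{s:jac} are
\[
u_0=\alpha\,e^{-2\pi S},\qquad u_0'=\Lambda^{-1}\alpha'\,e^{2\pi S},\qquad v_2=s_2+i\,(Y_{12}x_1+Y_{22}x_2).
\]
These formulae define a map $\Psi:(\alpha,\alpha',x_2,s_2)\mapsto(u_0,u_0',v_2)$ which is smooth across $p=0$. By \eqref{e:volO}, the density of $\Psi^*\vol_\Omega$ is $|\rho/dp|^2\,Y_{22}\,rA/\pi$, which is positive. So $\Psi$ is a local diffeomorphism.

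The image of $\Psi$ contains all the points with $u_0'=0$. Indeed, take $\alpha'=0$ and fix $\im v_2$. As $h$ decreases from $0$ to $-1$, the function $y_1$ runs from $+\infty$ to $-\infty$, because $\Gamma$ has a pole at each end. The translates of these points under $\IZ^2$ cover the locus $\zeta=0$. It is therefore enough to show that $g$ is smooth and positive definite in the coordinates $(\alpha,\alpha',x_2,s_2)$.

The form $\Theta_2$ is smooth in these coordinates. From \eqref{e:y1} we get $\Theta_1-\nu\Theta_2=\theta+\beta$, where
\[
\theta=ds_1-\frac{r+h}{4\pi r}\,d\arg p,\qquad \beta=2\im\big((\partial_pS)\,dp\big)-\nu\Theta_2 .
\]
The form $\beta$ is smooth, and so is $\vartheta:=4\pi r\,\theta=\im(\bar\alpha\,d\alpha-\bar\alpha'd\alpha')$. The Hopf description of flat space reads
\[
\frac{dh^2+|dp|^2}{4\pi r}+4\pi r\,\theta^2=\frac{|d\alpha|^2+|d\alpha'|^2}{2\pi}.
\]
Substituting in \eqref{e:gdiag}, we obtain
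\begin{equation}\label{e:gnut}
\begin{split}
g={}&\frac{|d\alpha|^2+|d\alpha'|^2}{2\pi}+A_*\,dh^2+W_*\,|dp|^2+\frac{-A_*\vartheta^2+2\vartheta\beta+4\pi r\beta^2}{1+4\pi rA_*}\\
&+Y_{22}\,(dx_2+\nu\,dh)^2+Y_{22}^{-1}\,\Theta_2^2 .
\end{split}
\end{equation}
This is smooth, since the denominator equals $4\pi rA>0$. It is semi-definite by continuity, and its volume density $rW/\pi$ is positive. So it is a Riemannian metric, and it is K\"ahler by continuity.
\end{proof}

\begin{definition}
Let $g$ be the K\"ahler metric on $X_t$ given by \eqref{e:gdiag} on the twenty tubes and by \eqref{e:sf} elsewhere. The \emph{approximate metric} is $\hat g=\ell\,g$. Its \emph{error} is the smooth function $F$ defined by $L\vol_\Omega=(1+F)\vol_g$.
\end{definition}

By \eqref{e:volO} and \eqref{e:e}, we have $F=e/W$ on the tubes and $F=0$ elsewhere.

\section{The estimates}\label{s:est}

\subsection{Curvature}

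\begin{proposition}\label{p:curv}
For every $k\ge0$ we have $|\nabla^k\Rm|\le C_k$ and $|\nabla^kF|\le C_k/L$ on $X_t$, with respect to $\hat g$.
\end{proposition}

\begin{proof}
By continuity we need only consider points on smooth fibers. Translating by the lattice, we may assume that $x\in[0,1]^2$ at the given point. There are three cases.\\

\noindent\emph{Case 1: the point lies over a regular point.} Here $F=0$. Use the disc of lemma \ref{l:regular}, and denote values at the given point by a superscript $\circ$. Define new coordinates by
\[
v=v^\circ+(Y^\circ)^{1/2}\,\hat v,\qquad \sigma=(W_0^\circ)^{-1/2}\,\hat\sigma ,
\]
and note that $W_0^\circ\ge cL^2$. We work on the unit ball in $(\hat v,\hat\sigma)$, and all bounds are meant in every $C^k$ norm.

By the lemma and Cauchy's estimates, $Y-Y^\circ$ and $dZ/d\hat\sigma$ are $O(L^{-1})$. The matrix $(Y^\circ)^{-1/2}$ is bounded. So $\hat Y=(Y^\circ)^{-1/2}Y(Y^\circ)^{-1/2}$ is $\mathrm{Id}+O(L^{-1})$, and $W_0/W_0^\circ=1+O(L^{-1})$. The function
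\[
x=x^\circ+(Y^\circ)^{-1/2}\,\hat Y^{-1}\Big(\im\hat v-(Y^\circ)^{-1/2}(Y-Y^\circ)x^\circ\Big)
\]
is bounded, hence $(Y^\circ)^{-1/2}\eta=d\hat v+O(L^{-1})\,d\hat\sigma$. By \eqref{e:sf}, the metric $g$ differs from the Euclidean metric by $O(L^{-1})$. This bounds the curvature of $g$ and its derivatives. Multiplying $g$ by $\ell\ge1$ only improves the bounds.\\

\noindent\emph{Case 2: the point lies in a tube, and $(x_1,p)$ is at distance at least $1/\ell$ from the poles.} By \eqref{e:gdiag}, an orthonormal coframe for $\hat g$ is
\begin{align*}
&\epsilon^1=(\ell A)^{1/2}dx_1, && \epsilon^2+i\epsilon^3=(\ell W)^{1/2}dp, && \epsilon^4=(\ell/A)^{1/2}(\Theta_1-\nu\Theta_2),\\
&\epsilon^5=(\ell Y_{22})^{1/2}(dx_2+\nu\,dx_1), && \epsilon^6=(\ell/Y_{22})^{1/2}\Theta_2 .
\end{align*}
Put $R=(\ell A)^{1/2}\ge1$. For a function $f$ of $(x_1,p)$ and a positive function $M$, write $f=\bO(M)$ if for each $k\ge0$ the derivatives of $f$ of order $k$ are bounded by $C_kMR^k$ in our region. These classes multiply in the obvious way. If $f=\bO(M)$ and $f\ge cM$, then $f^{\pm1/2}=\bO(M^{\pm1/2})$.

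On functions of $(x_1,p)$, the vector fields of the dual frame act as $R^{-1}\partial_{x_1}$, as $(\ell W)^{-1/2}\partial_{p_j}$, or as zero. We claim that
\begin{equation}\label{e:symbols}
A,\ W,\ V_{11}=\bO(A),\qquad e=\bO(A/L).
\end{equation}
For $|p|\ge1$ this is lemma \ref{l:AW}(2). For $|p|\le2$, the derivatives of $\Gamma$ of order $k$ are $O(\ell^{k+1})$ in our region. So $A\asymp R\asymp\ell$, and \eqref{e:symbols} follows from lemma \ref{l:AW}(1). We also have
\[
Y_{22}=\bO(L),\qquad \nu,\ \partial_pY_{12},\ \partial_pY_{22}=\bO(L^{-1}),\qquad \partial_p\nu=\bO(L^{-2}).
\]
It follows that the dual frame preserves the class $\bO(1)$, and that $LF=Le/W=\bO(1)$.

It is now enough to check that the coefficients of the $d\epsilon^i$ in the coframe are $\bO(1)$, since the connection coefficients are constant linear combinations of them. Differentiating the scalar factors gives terms in $d\log A$, $d\log W$ and $d\log Y_{22}$, whose coefficients are $\bO(1)$. For the other terms we use \eqref{e:dtheta}. The coefficients of $dx_1$ and $dp$ are $\bO(R^{-1})$, those of $dx_2$ are $\bO(1)$, and that of $\Theta_2$ is $\bO(L^{1/2})$. The terms of $d\epsilon^4$ containing $\partial_pV_{11}$ or $\partial_{x_1}W$ are
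\[
\bO\big((\ell/A)^{1/2}\cdot AR\cdot R^{-2}\big)=\bO(1).
\]
Every remaining term contains a derivative of $Y_{12}$, $Y_{22}$ or $\nu$. Such a term is $\bO(\ell^{1/2}L^{-1})$ in $d\epsilon^4$ and $d\epsilon^6$, and $\bO(\ell^{1/2}L^{-3/2})$ in $d\epsilon^5$.\\

\noindent\emph{Case 3: the point lies in a tube, and $r\le1/\ell$.} We use the coordinates of lemma \ref{l:smooth}, rescaled by
\[
(\alpha,\alpha')=\ell^{-1/2}(\hat\alpha,\hat\alpha'),\qquad x_2=x_2^\circ+(\ell L)^{-1/2}\hat x_2,\qquad s_2=(L/\ell)^{1/2}\hat s_2 .
\]
We work on the fixed domain $|\hat\alpha|^2+|\hat\alpha'|^2<4$, $|\hat x_2|<1$, $\hat s_2\in\IR$. Again ``bounded'' means bounded in every $C^k$ norm, in the new coordinates.

The quantities $\ell h$, $\ell p$, $\ell r$ and $\ell\vartheta$ are given by fixed polynomials. The functions $A_*/\ell$, $W_*/\ell$ and $Y_{22}/L$ are bounded, and bounded below by a positive constant. The forms
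\[
(\ell L)^{1/2}(dx_2+\nu\,dh),\qquad (\ell/L)^{1/2}\Theta_2,\qquad \beta
\]
are bounded. For the last one, note that $\partial_pS=\partial_pJ+x_2\,\partial_pY_{12}$ does not involve $a$. Multiplying \eqref{e:gnut} by $\ell$, we see that every term of $\hat g$ is bounded. The volume density of $\hat g$ in the new coordinates is $rW/\pi\ge1/(4\pi^2)$. So $\hat g$ is uniformly positive definite, and its curvature is bounded with all derivatives. Finally
\[
LF=L(\kappa-1)\,\frac{4\pi r\,(\Gamma+\mu_1)}{1+4\pi rW_*}
\]
is bounded, because $4\pi r\Gamma$ is $1$ plus $r$ times a fixed smooth function of $(h,p)$.
\end{proof}

\subsection{The error and the local volumes}

\begin{lemma}\label{l:error}
$\int_{X_t}F^2\vol_{\hat g}\le C\ell^4L^{-2}$.
\end{lemma}

\begin{proof}
On a tube, $\vol_{\hat g}=\ell^3W\,dx\,ds\,dp_1dp_2$, with $x,s\in[0,1]^2$. On the part $|p|\le1$ we have $|F|\le C/L$, and the integral of $W$ is at most $C\ell$. On the part $|p|\ge1$ we have $F^2W=e^2/W\le CL^{-2}|p|^2e^{-2|p|}$.
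\end{proof}

To each point $q\in X_t$ we attach an open set $T_q$. If $\pi(q)$ is regular, $T_q$ is the preimage of the disc of lemma \ref{l:regular}. Otherwise it is the tube containing $q$. In both cases the torus $(\IR/\IZ)^2$ acts on $T_q$ by isometries, through translations in $s$. Since $g\ge W|dp|^2$, the distance from the orbit of $q$ to the complement of $T_q$ is at least $cL$.

\begin{lemma}\label{l:vol}
Every ball of radius one in $(X_t,\hat g)$ has volume at least $c/L$.
\end{lemma}

\begin{proof}
We may assume that the center $q$ lies on a smooth fiber. Since $V^{-1}$ is bounded, the orbit of $q$ is covered by at most $C\ell$ balls of radius $\frac12$ centered on it. So its $\frac12$-neighborhood is covered by at most $C\ell$ isometric copies of the unit ball around $q$. It is enough to show that this neighborhood has volume at least $c\ell/L$.

A path in the variables $(x,p)$ lifts to a path along which $\Theta=0$. Its length is then measured by $\ell\,(\sum V_{jk}dx_jdx_k+W|dp|^2)$.

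Suppose that $\pi(q)$ is regular. Then $V\le CL$, and the neighborhood contains all points with
\[
|x-x^\circ|\le c\,(\ell L)^{-1/2},\qquad |\sigma|\le c\,(\ell W_0^\circ)^{-1/2}.
\]
They form a set of volume at least $c\,\ell^3W_0^\circ\cdot(\ell L)^{-1}\cdot(\ell W_0^\circ)^{-1}=c\ell/L$.

In a tube we have $V_{11},W\le C(\ell+1/r)$, where $r$ is the distance to the nearest pole. The integral of $r^{-1/2}$ over a segment of length $\epsilon<1$ is at most $C\epsilon^{1/2}$. So the neighborhood contains almost all points with
\[
|x_1-x_1^\circ|\le c/\ell,\qquad |p-p^\circ|\le c/\ell,\qquad |x_2-x_2^\circ|\le c\,(\ell L)^{-1/2}.
\]
As $W\ge c$, these form a set of volume at least $c\,(\ell L)^{-1/2}\ge c\ell/L$.
\end{proof}

\subsection{Short loops}

\begin{lemma}\label{l:loops}
Through every point $q\in X_t$ there is a loop of $\hat g$-length at most $C(\ell/L)^{1/2}$ which is not contractible in $T_q$.
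\end{lemma}

\begin{proof}
Take the orbit of $q$ under the translations in $s_2$. If $\pi(q)$ is regular, then $T_q$ retracts onto a fiber and the loop is a non-zero lattice vector. If $T_q$ is a tube, the loop lifts to the covering $N\times\IC^*$, where it winds once around $\IC^*$. So it is not contractible in $T_q$.

On a smooth fiber, the square of its length is
\[
\ell\,V^{22}=\frac{\ell}{Y_{22}-Y_{12}^2/V_{11}}\le\frac{C\ell}{L}.
\]
By continuity the same bound holds on the singular fibers.
\end{proof}

\begin{remark}
The following observation is not used in the proof, but it explains our choice of fibration. In the semi-flat metric, the inverse of the squared length of our loop is $Y_{22}-Y_{12}^2/Y_{11}$. This function has to be large over one of the two spheres and to decrease along the neck, although the loop vanishes nowhere over that sphere. If the fibers were products of elliptic curves, the function would be harmonic, and the maximum principle would forbid this. A varying off-diagonal period makes it superharmonic instead.
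\end{remark}

\section{The correction}\label{s:correct}

The next statement has nothing to do with the particular geometry of $X_t$. It involves no bound on the diameter, the injectivity radius or the first eigenvalue.

\begin{proposition}\label{p:correct}
Given constants $C_k$, $k\ge0$, there are constants $\varepsilon>0$ and $C_k'$ with the following property. Let $(X,\omega)$ be a compact connected K\"ahler threefold, and $F$ a smooth function on $X$, such that
\[
|F|\le\tfrac14,\qquad |\nabla^k\Rm|+|\nabla^kF|\le C_k\ \ (k\ge0),\qquad \int_XF^2\le\varepsilon\,\inf_{q\in X}\Vol B(q,1).
\]
Let $\omega'$ be the K\"ahler form in the class of $\omega$ for which $\omega'^3$ is a constant multiple of $(1+F)\,\omega^3$. Then $\frac78\omega\le\omega'\le\frac98\omega$, and the curvature of $\omega'$ satisfies $|\nabla^k\Rm|\le C_k'$ for all $k$.
\end{proposition}

\begin{proof}
In this proof $C$ and $c$ depend only on the $C_k$. Let $\bar F$ be the mean of $F$, and put $F_0=(F-\bar F)/(1+\bar F)$. Then $F_0$ has mean zero, $1+F_0$ lies between $\frac12$ and $2$, and $\|F_0\|_{L^2}\le2\|F\|_{L^2}$. For $0\le\tau\le1$, theorem \ref{t:yau} gives a K\"ahler form $\omega+\gamma_\tau$, with $\gamma_\tau$ exact, such that
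\[
(\omega+\gamma_\tau)^3=(1+\tau F_0)\,\omega^3 .
\]
We have $\gamma_0=0$ and $\omega+\gamma_1=\omega'$. Let $|\gamma_\tau|^2$ be the sum of the squares of the eigenvalues of $\gamma_\tau$ with respect to $\omega$. The function $M(\tau)=\sup_X|\gamma_\tau|$ is continuous. We show that, if $\varepsilon$ is small,
\begin{equation}\label{e:gap}
M(\tau)\le\tfrac14\quad\Longrightarrow\quad M(\tau)\le\tfrac18 .
\end{equation}

Assume that $M=M(\tau)\le\frac14$, and drop the subscript $\tau$. In the charts of proposition \ref{p:charts}, the form $\omega+\gamma$ satisfies the hypotheses of proposition \ref{p:ek}. Hence its coefficients have bounded derivatives of each order near the center of every chart. In particular $|\gamma|$ is a $C$-Lipschitz function on $X$, with $C\ge1$.

Let $\sigma_1,\sigma_2,\sigma_3$ be the elementary symmetric functions of the eigenvalues of $\gamma$. Since $\gamma$ is exact, $\int\gamma^2\wedge\omega=0$. That is, $\int\sigma_2=0$, and therefore $\|\gamma\|_{L^2}=\|\sigma_1\|_{L^2}$. The equation reads $\sigma_1=\tau F_0-\sigma_2-\sigma_3$, and $|\sigma_2|+|\sigma_3|\le2|\gamma|^2\le\frac12|\gamma|$. We conclude that
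\[
\|\gamma\|_{L^2}\le2\|F_0\|_{L^2}\le4\|F\|_{L^2}.
\]

Let $q$ be a point where $|\gamma|=M$. Then $|\gamma|\ge M/2$ on the ball of radius $M/(2C)$ around $q$. By the Bishop-Gromov inequality this ball has volume at least $cM^6\Vol B(q,1)$. So
\[
cM^8\Vol B(q,1)\le\|\gamma\|_{L^2}^2\le16\,\varepsilon\Vol B(q,1),
\]
which proves \eqref{e:gap} for small $\varepsilon$.

Since $M(0)=0$, continuity and \eqref{e:gap} give $M(1)\le\frac18$. The estimates in the charts then apply to $\omega'$, and they bound its curvature and all the covariant derivatives of the curvature.
\end{proof}

\section{Collapsed Calabi-Yau threefolds}\label{s:main}

\subsection{The main theorem}

We can now put the preceding sections together.

\begin{theorem}\label{t:main}
There are a closed simply connected six-manifold $X$, and constants $L_0$, $C$ and $C_k$, with the following property. For every $L\ge L_0$ the manifold $X$ carries a projective complex structure and a Ricci-flat K\"ahler metric $g_L$, of holonomy $SU(3)$, such that at every point $q\in X$
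\[
|\sec_{g_L}|\le1,\qquad |\nabla^k\Rm_{g_L}|\le C_k\ \ (k\ge1),\qquad \inj_{g_L}(q)\le C\sqrt{\frac{\log L}{L}} .
\]
\end{theorem}

\begin{proof}
Take the threefold $X_t$ with $t=e^{-L}$. Its underlying manifold $X$ does not depend on $L$, and it is simply connected by proposition \ref{p:cy}.

Consider the approximate metric $\hat g$ and its error $F$. By proposition \ref{p:curv} they satisfy the pointwise hypotheses of proposition \ref{p:correct}, with constants independent of $L$. By lemmas \ref{l:error} and \ref{l:vol},
\[
\frac{\int F^2\vol_{\hat g}}{\inf_q\Vol_{\hat g}B(q,1)}\le\frac{C(\log L)^4}{L}\longrightarrow0 .
\]
So for large $L$ proposition \ref{p:correct} gives a K\"ahler metric $g'$ with $\frac78\hat g\le g'\le\frac98\hat g$, whose curvature and its derivatives are bounded independently of $L$. The volume form of $g'$ is a constant multiple of $\vol_\Omega$, so $g'$ is Ricci-flat.

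Let $q\in X$, and let $\varrho\le C(\ell/L)^{1/2}$ be the $g'$-length of the loop of lemma \ref{l:loops}. The $g'$-ball of radius $\varrho$ around $q$ contains this loop and is contained in $T_q$. Hence the ball is not contractible, and $\inj_{g'}(q)\le\varrho$. We obtain $g_L$ by multiplying $g'$ by a constant, independent of $L$, so that $|\sec|\le1$.

Finally, a compact simply connected Ricci-flat K\"ahler manifold is a product of factors of holonomy $SU(m)$ or $Sp(m)$, each of complex dimension at least two \cite{Beauville}. In dimension three there can be only one factor, of holonomy $SU(3)$. Then $h^{2,0}=0$, and $X_t$ is projective by Kodaira's embedding theorem.
\end{proof}

\subsection{Consequences}

\subsubsection{The question of Cheeger, Fukaya and Gromov}

By \cite{CGT}, bounded curvature and small injectivity radius imply that the volumes of all unit balls of $g_L$ tend to zero. So for large $L$ the theorem of \cite{CFG} applies. It provides a metric $C^1$-close to $g_L$ and a compatible nilpotent Killing structure of positive rank. The orbits of such a structure are generated by local Killing fields.

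\begin{corollary}\label{c:cfg}
No Ricci-flat metric on $X$ is compatible with a nilpotent Killing structure of positive rank. In particular, the theorem of Huang, Rong and Wang quoted in section 1.1 becomes false if the diameter bound is dropped and the collapse is measured by the volumes of unit balls.
\end{corollary}

\begin{proof}
A Ricci-flat metric is real analytic \cite{DK}. Since $X$ is simply connected, every germ of a Killing field extends to $X$ \cite{Nomizu}. By Bochner's theorem the extension is parallel. Its dual one-form is then harmonic, and it vanishes because $b_1(X)=0$.
\end{proof}

\subsubsection{Other dimensions}

\begin{corollary}
There are closed simply connected manifolds with Ricci-flat K\"ahler metrics satisfying \eqref{e:collapse} in complex dimension $n=3$ and in every complex dimension $n\ge5$. There are none for $n=1,2$.
\end{corollary}

\begin{proof}
For $n\ge5$, take a smooth hypersurface of degree $n-1$ in $\IP^{n-2}$, with a fixed Ricci-flat K\"ahler metric scaled so that $|\sec|\le1$. It is simply connected. Its product with $(X,g_L)$ has $|\sec|\le1$, and the injectivity radius of a product is at most that of either factor. The cases $n=1,2$ were explained in section 1.1.
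\end{proof}

\section{Outlook}\label{s:outlook}

We have shown that collapse with bounded curvature does not force a Ricci-flat manifold to have a flat factor, or any local symmetry. Several questions are left unanswered by our construction.

\begin{itemize}
\item Our examples in higher dimension are products. It is natural to look for irreducible ones, with holonomy $SU(n)$ for $n\ge4$, or $G_2$. Abelian fibrations over a base of higher dimension are candidates. They would require local models at the singular points of the discriminant, and a more accurate approximate metric.

\item We do not know which Calabi-Yau threefolds can collapse in this way. By \cite{CG} the Euler characteristic must vanish. One may ask whether a threefold which collapses with bounded curvature always deforms to one fibered in abelian surfaces.

\item In our examples the injectivity radius tends to zero, but the total volume tends to infinity. Can a closed simply connected manifold carry Ricci-flat metrics with $|\sec|\le1$ and arbitrarily small volume?
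\end{itemize}

\begin{thebibliography}{99}

\bibitem{Beauville} A.~Beauville, \emph{Vari\'et\'es k\"ahleriennes dont la premi\`ere classe de Chern est nulle}, J. Differential Geom. {\bf 18} (1983), 755--782.

\bibitem{CFG} J.~Cheeger, K.~Fukaya and M.~Gromov, \emph{Nilpotent structures and invariant metrics on collapsed manifolds}, J. Amer. Math. Soc. {\bf 5} (1992), 327--372.

\bibitem{CG} J.~Cheeger and M.~Gromov, \emph{Collapsing Riemannian manifolds while keeping their curvature bounded, I and II}, J. Differential Geom. {\bf 23} (1986), 309--346, and {\bf 32} (1990), 269--298.

\bibitem{CGT} J.~Cheeger, M.~Gromov and M.~Taylor, \emph{Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds}, J. Differential Geom. {\bf 17} (1982), 15--53.

\bibitem{CT} J.~Cheeger and G.~Tian, \emph{Curvature and injectivity radius estimates for Einstein 4-manifolds}, J. Amer. Math. Soc. {\bf 19} (2006), 487--525.

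\bibitem{CVZ} G.~Chen, J.~Viaclovsky and R.~Zhang, \emph{Collapsing Ricci-flat metrics on elliptic K3 surfaces}, arXiv:1910.11321.

\bibitem{DK} D.~DeTurck and J.~Kazdan, \emph{Some regularity theorems in Riemannian geometry}, Ann. Sci. \'Ecole Norm. Sup. {\bf 14} (1981), 249--260.

\bibitem{Fay} J.~Fay, \emph{Theta functions on Riemann surfaces}, Lecture Notes in Math. {\bf 352}, Springer, 1973.

\bibitem{Foscolo} L.~Foscolo, \emph{ALF gravitational instantons and collapsing Ricci-flat metrics on the K3 surface}, J. Differential Geom. {\bf 112} (2019), 79--120.

\bibitem{GSVY} B.~Greene, A.~Shapere, C.~Vafa and S.-T.~Yau, \emph{Stringy cosmic strings and noncompact Calabi-Yau manifolds}, Nucl. Phys. {\bf B337} (1990), 1--36.

\bibitem{GTZ} M.~Gross, V.~Tosatti and Y.~Zhang, \emph{Collapsing of abelian fibered Calabi-Yau manifolds}, Duke Math. J. {\bf 162} (2013), 517--551.

\bibitem{GW} M.~Gross and P.~M.~H.~Wilson, \emph{Large complex structure limits of K3 surfaces}, J. Differential Geom. {\bf 55} (2000), 475--546.

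\bibitem{HSVZ} H.-J.~Hein, S.~Sun, J.~Viaclovsky and R.~Zhang, \emph{Nilpotent structures and collapsing Ricci-flat metrics on the K3 surface}, J. Amer. Math. Soc. {\bf 35} (2022), 123--209.

\bibitem{HRW} S.~Huang, X.~Rong and B.~Wang, \emph{Collapsing geometry with Ricci curvature bounded below and Ricci flow smoothing}, SIGMA {\bf 16} (2020), 123, arXiv:2008.12419.

\bibitem{Li} Y.~Li, \emph{A gluing construction of collapsing Calabi-Yau metrics on K3 fibred 3-folds}, arXiv:1809.08120.

\bibitem{LZ} R.~Liang and Y.~Zhang, \emph{Complete Calabi-Yau metrics on noncompact abelian fibered threefolds}, arXiv:2501.15205.

\bibitem{Mumford} D.~Mumford, \emph{An analytic construction of degenerating abelian varieties over complete rings}, Compositio Math. {\bf 24} (1972), 239--272.

\bibitem{NT} A.~Naber and G.~Tian, \emph{Geometric structures of collapsing Riemannian manifolds II}, J. Reine Angew. Math. {\bf 744} (2018), 103--132.

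\bibitem{Nakamura} I.~Nakamura, \emph{Relative compactification of the N\'eron model and its application}, in Complex analysis and algebraic geometry, Iwanami Shoten, 1977, 207--225.

\bibitem{Namikawa} Y.~Namikawa, \emph{On the canonical holomorphic map from the moduli space of stable curves to the Igusa monoidal transform}, Nagoya Math. J. {\bf 52} (1973), 197--259.

\bibitem{Nomizu} K.~Nomizu, \emph{On local and global existence of Killing vector fields}, Ann. of Math. {\bf 72} (1960), 105--120.

\bibitem{OV} H.~Ooguri and C.~Vafa, \emph{Summing up Dirichlet instantons}, Phys. Rev. Lett. {\bf 77} (1996), 3296--3298.

\bibitem{PP} H.~Pedersen and Y.~S.~Poon, \emph{Hamiltonian constructions of K\"ahler-Einstein metrics and K\"ahler metrics of constant scalar curvature}, Commun. Math. Phys. {\bf 136} (1991), 309--326.

\bibitem{Saito} M.-H.~Saito, \emph{Prepotentials of Yukawa couplings of certain Calabi-Yau 3-folds and mirror symmetry}, in The arithmetic and geometry of algebraic cycles (Banff, 1998), Kluwer, 2000.

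\bibitem{TY} G.~Tian and S.-T.~Yau, \emph{Complete K\"ahler manifolds with zero Ricci curvature, I}, J. Amer. Math. Soc. {\bf 3} (1990), 579--609.

\bibitem{WZ} M.~Wang and W.~Ziller, \emph{Einstein metrics on principal torus bundles}, J. Differential Geom. {\bf 31} (1990), 215--248.

\bibitem{Wang} Y.~Wang, \emph{On the $C^{2,\alpha}$ regularity of the complex Monge-Amp\`ere equations}, Math. Res. Lett. {\bf 19} (2012), 939--946.

\bibitem{WY} D.~Wu and S.-T.~Yau, \emph{Invariant metrics on negatively pinched complete K\"ahler manifolds}, J. Amer. Math. Soc. {\bf 33} (2020), 103--133, arXiv:1711.09475.

\bibitem{Yau} S.-T.~Yau, \emph{On the Ricci curvature of a compact K\"ahler manifold and the complex Monge-Amp\`ere equation, I}, Comm. Pure Appl. Math. {\bf 31} (1978), 339--411.

\bibitem{Zharkov} I.~Zharkov, \emph{Limiting behavior of local Calabi-Yau metrics}, Adv. Theor. Math. Phys. {\bf 8} (2004), 395--420.

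\end{thebibliography}

\end{document}
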